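# Noncommutative quasiminimal division rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every countable field $k$ we construct a noncommutative division ring with centre $k$ that expands to a quasiminimal pregeometry structure. Hence there are noncommutative quasiminimal division rings, and nonabelian quasiminimal groups, of every uncountable cardinality. This refutes the conjecture that quasiminimal groups are abelian. It also answers the question of Pillay and Tanović on regular groups, and the existence questions of Hyttinen, Lessmann and Shelah on groups and division rings with a homogeneous pregeometry.

## 1. Introduction

Reineke [Re] proved that an infinite group is abelian if all its definable subsets are finite or cofinite. An uncountable structure is *quasiminimal* if all its definable subsets are countable or cocountable. A structure $N$ *carries an $\omega$-homogeneous pregeometry* if it has an invariant pregeometry of dimension $|N|$ such that, for finite $A$, the complement of the closure of $A$ is a single $\mathrm{Aut}(N/A)$-orbit. Four questions ask how far Reineke's theorem extends.

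1. Is every quasiminimal group abelian? (See [Ma] and [GK, Conjecture 1].)
2. Is every regular group abelian? (Pillay and Tanović [PT].)
3. Is there a nonabelian group carrying an $\omega$-homogeneous pregeometry? Such groups are called *non-classical*. (See [Hy] and [HLS, §1].)
4. Is there a noncommutative division ring carrying an $\omega$-homogeneous pregeometry? (See [HLS, §1].)

**Previous results.** Hyttinen, Lessmann and Shelah [HLS] showed that a non-classical group is unstable and has exactly two conjugacy classes modulo its centre. Gogacz and Krupiński [GK] constructed a group of size $\aleph_1$ with two conjugacy classes in which nontrivial elements have countable centralizers. They left open whether it is quasiminimal or regular. Commutativity was proved by Moconja [Mo] for pure quasiminimal groups having an $\emptyset$-definable partial order with uncountable chains, and by Haykazyan [Ha] for groups with a locally modular homogeneous pregeometry. To my knowledge, all four questions have remained open.

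We answer them with an example satisfying a stronger condition. Write tp for quantifier-free type. Following [BHHKK], a structure in a countable language, with a pregeometry $\mathrm{Cl}$, is a *quasiminimal pregeometry structure* if the following hold.

- **QM1.** Whether $a\in\mathrm{Cl}(\bar b)$ depends only on $\mathrm{tp}(a,\bar b)$.
- **QM2.** The dimension is infinite.
- **QM3.** Closures of finite sets are countable.
- **QM4.** If $H,H'$ are enumerated countable closed sets of the same type, $a\notin H$ and $a'\notin H'$, then $\mathrm{tp}(H,a)=\mathrm{tp}(H',a')$.
- **QM5.** If $H,H'$ are countable closed or empty, $\mathrm{tp}(H,\bar b)=\mathrm{tp}(H',\bar b')$ and $a\in\mathrm{Cl}(H\bar b)$, then $\mathrm{tp}(H,\bar b,a)=\mathrm{tp}(H',\bar b',a')$ for some $a'$.

**Theorem A.** *For every countable field $k$ there is a countable noncommutative division ring with centre $k$ that expands to a quasiminimal pregeometry structure.*

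**Corollary B.** *For every countable field $k$ and every uncountable cardinal $\kappa$ there is a division ring $N$ of cardinality $\kappa$, with centre $k$, such that:*

1. *$N$ and the nonabelian group $N^\times$ are quasiminimal and carry $\omega$-homogeneous pregeometries in which finite sets have countable closure.*
2. *The monster model of $N^\times$ is a nonabelian regular group. It is generically stable if $\kappa>\aleph_1$.*
3. *If $k=\mathbb F_2$, then $N^\times$ has exactly two conjugacy classes.*

The examples thus occur in uncountably categorical classes that are quasiminimal excellent in Zilber's sense. We do not claim that these classes are excellent in Shelah's sense.

**Related work.** Hyttinen and Kangas [HK] develop an independence calculus for quasiminimal classes, with bounded closure in place of algebraic closure. They obtain canonical bases by adding only countably many sorts of imaginaries, and use the calculus to find groups. Non-classical groups appear there only as an obstacle.

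**Method.** We first prove homogeneity and stationarity directly for a class of division rings (§§2–6). We then add countably many kinds of codes for bases, using Hrushovski's predimension method [Hr], and obtain a quasiminimal class (§7).

The algebra rests on Cohn's coproducts. Measuring a division ring by its universal derivation goes back to Schofield [Sc]. Our homological conditions and Lemma 5.1 are analogues of the hypotheses and main result of Jaikin-Zapirain [JZ] for free groups. The proof of that lemma adapts Sweedler's coring argument [Sw].

## 2. Preliminaries

All rings are $k$-algebras, all homomorphisms are $k$-linear, all bimodules are $k$-central, and $\otimes=\otimes_k$. A *subring* of a division ring means a division subalgebra. Generation, written $\langle\,\cdot\,\rangle$, is meant in this sense.

Put $S^e=S\otimes S^o$. An $S$-bimodule is a left $S^e$-module by $(a\otimes b^o)m=amb$, and a right one by $m(a\otimes b^o)=bma$. The bimodule $\Omega_{S/A}=\ker(S\otimes_AS\to S)$ is generated by the elements $dx=x\otimes1-1\otimes x$. It represents derivations vanishing on $A$. Put $\Omega_S=\Omega_{S/k}$. For division rings $A\subseteq D$ there is an exact sequence
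$$0\to D\otimes_A\Omega_A\otimes_AD\to\Omega_D\to\Omega_{D/A}\to0.\tag{1}$$

Write $H_n(S,P)=\mathrm{Tor}_n^{S^e}(P,S)$ for Hochschild homology. Thus
$$H_1(S,P)=\ker(P\otimes_{S^e}\Omega_S\to P),\qquad H_2(S,P)=\mathrm{Tor}_1^{S^e}(P,\Omega_S).$$
Let $Y$ be a division ring, $P$ a right $S\otimes Y$-module and $N$ a left one. The bar resolution $S\otimes S^{\otimes n}\otimes N$ is free over $S\otimes Y$, so
$$\mathrm{Tor}_n^{S\otimes Y}(P,N)=H_n(S,P\otimes_YN).\tag{2}$$
Here $S$ acts on the right through $P$ and on the left through $N$. In particular, for bimodules over a division ring $D$,
$$\mathrm{Tor}_n^{D^e}(P,Q)=H_n(D,Q\otimes_DP)=H_n(D,P\otimes_DQ).\tag{3}$$
We freely use that Tor commutes with directed colimits, including colimits in the ring.

We need the following published results. Let $L\subseteq B,C$ be division rings, and let $S=B*_LC$ be their ring coproduct.

- **(C1)** $S$ contains $B$ and $C$, with intersection $L$, and is a free ideal ring. In particular, submodules of free $S$-modules are free. A square matrix is *full* if it does not factor through a free module of smaller rank. Universally inverting the full matrices gives a division ring $B\circ_LC\supseteq S$. [Co1, Chapters 4–5]
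- **(C2)** For $D=B\circ_LC$ we have $D\otimes_SD=D$ and $\mathrm{Tor}^S_n(D,D)=0$ for $n>0$. [BD; Sc, Chapter 4]
- **(C3)** The tensor ring of a bimodule over a division ring is a free ideal ring, and so embeds in a division ring. [Co2, §2.6 and Chapter 7]
- **(C4)** An isomorphism between two subrings of a division ring is induced by an inner automorphism of a larger division ring. [Co1, §5.5]

By (C2), $H_*(S,P)=H_*(D,P)$ and $P\otimes_{S^e}\Omega_S=P\otimes_{D^e}\Omega_D$ for all $D$-bimodules $P$.

A derivation on $S$ is a pair of derivations on $B$ and $C$ agreeing on $L$. Hence
$$0\to S\otimes_LS\to(S\otimes_BS)\oplus(S\otimes_CS)\to S\to0\tag{4}$$
is exact. This gives the Mayer–Vietoris sequence
$$\cdots\to H_n(L,P)\to H_n(B,P)\oplus H_n(C,P)\to H_n(S,P)\to H_{n-1}(L,P)\to\cdots.$$

The next criterion is a standard consequence of these facts.

**Lemma 2.1.** *Let $L\subseteq B,C$ be subrings of a division ring $F$. The map $S\to F$ extends to an embedding of $B\circ_LC$ if and only if $F\otimes_LF\to(F\otimes_BF)\oplus(F\otimes_CF)$ is injective.*

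*Proof.* By (4), the kernel of this map is $\mathrm{Tor}_1^S(F,F)$. Necessity follows from (C2).

Conversely, suppose this kernel is zero. Let $\alpha$ be a full $n\times n$ matrix, and let $N=S^n/J$ be the image of $\mathrm{coker}\,\alpha$ in $F\otimes_S\mathrm{coker}\,\alpha\cong F^r$. Then $F\otimes_SN\cong F^r$. Since $S$ is hereditary, $\mathrm{Tor}_1^S(F,N)$ embeds in $\mathrm{Tor}_1^S(F,F^r)=0$. So the free module $J$ has rank $n-r$. As $\alpha$ factors through $J$, we get $r=0$. Thus every full matrix is invertible over $F$. ∎

## 3. Frames

We need compatible division rings of fractions for tensor products of division rings. Fix a division ring $\mathbb X$ such that every countable division ring embeds in $\mathbb X$, and every isomorphism between countable subrings is induced by an inner automorphism. It exists by (C1) and $\omega_1$ rounds of applications of (C4).

A *frame* on a division ring $D$ is a division ring $U$ generated by $D$ and $\mathbb X$, in which $D$ and $\mathbb X$ commute elementwise. A subring $A\subseteq D$ has the induced frame $\langle A,\mathbb X\rangle$. An isomorphism of framed rings is one that extends to the frames, fixing $\mathbb X$ pointwise.

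For a subring $Y\subseteq\mathbb X$ put $D\{Y\}=\langle D,Y\rangle\subseteq U$. Conjugation by $\mathbb X^\times$ fixes $D$. So for an abstract countable division ring $Y$, the map $D\otimes Y\to D\{Y\}$ is independent of the embedding of $Y$ in $\mathbb X$. This map is a ring epimorphism, so tensor products of $D\{Y\}$-modules can be taken over either ring.

**Lemma 3.1.** *For countable $Y\subseteq\mathbb X$, the multiplication maps $\mathbb X\otimes_YD\{Y\}\to U$ and $D\{Y\}\otimes_Y\mathbb X\to U$ are injective. In particular, $D\otimes\mathbb X\subseteq U$.*

*Proof.* Let $x\in\mathbb X\setminus Y$ and $Y'=\langle Y,x\rangle$. Embed $Y'\circ_YY'$ in $\mathbb X$ over the first factor. The isomorphism between the two factors is inner. So some element of $\mathbb X^\times$ centralizes $Y$, and hence $D\{Y\}$, but not $x$.

Suppose $u_1,\dots,u_n\in D\{Y\}$ are left independent over $Y$ but not over $\mathbb X$. Take a shortest relation $\sum x_iu_i=0$, with one coefficient equal to $1$. Conjugate it by any element of $\mathbb X^\times$ centralizing $Y$ and subtract. By minimality all $x_i$ are fixed, so all lie in $Y$, a contradiction. The other side is symmetric. ∎

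For countable $Y$, call a left $D\otimes Y$-module $N$ *torsion-free* if it embeds in a left $D\{Y\}$-vector space. Equivalently, $N\to D\{Y\}\otimes_{D\otimes Y}N$ is injective, so the property passes to directed colimits. Define torsion-free right modules similarly.

**Lemma 3.2.** *Let $Y,Y'$ be countable division rings, $N$ a torsion-free left $D\otimes Y$-module, and $Q$ any $(Y',Y)$-bimodule. Then $Q\otimes_YN$ is a torsion-free left $D\otimes Y'$-module. The mirror statement holds for right modules.*

*Proof.* By taking a colimit, assume $Q$ is countable. Put $F=Y'\circ_kY$, and apply (C3) to $F\otimes_{Y'}Q\otimes_YF$. This places $Y$, $Y'$ and the bimodule $Q$ in one countable division ring, which we embed in $\mathbb X$. If $N\subseteq D\{Y\}^{(J)}$, then Lemma 3.1 gives
$$Q\otimes_YN\subseteq(\mathbb X\otimes_YD\{Y\})^{(J)}\subseteq U^{(J)}.\qquad∎$$

Let $L\subseteq B,C$ be subrings of a framed ring. We say that $B$ and $C$ are *free over $L$* if
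$$\langle B,C\rangle\{Y\}=B\{Y\}\circ_{L\{Y\}}C\{Y\}$$
for all countable $Y\subseteq\mathbb X$ and for $Y=\mathbb X$. Then $\langle B,C\rangle=B\circ_LC$, and its frame is determined by those of $B$ and $C$.

**Lemma 3.3.** *If $H_1(B*_LC,\,U\otimes_YU)=0$ for all countable $Y\subseteq\mathbb X$, then $B$ and $C$ are free over $L$.*

*Proof.* The bimodule structure is the one in (2). The hypothesis passes to $Y=\mathbb X$ by a colimit. We have $H_0(L,U\otimes_YU)=U\otimes_{L\{Y\}}U$, and likewise for $B$ and $C$. Apply Mayer–Vietoris and Lemma 2.1. ∎

## 4. An amalgamation class

Consider the following conditions on a countable framed division ring $D$.

- **(G1)** $\mathrm{Tor}_1^{D\otimes Y}(D\{Y\},D\{Y\})=0$ for every countable $Y$.
- **(G2)** For every countable framed $E$ satisfying (G1), the anti-isomorphism $D\otimes E^o\to E\otimes D^o$ given by $a\otimes b^o\mapsto b\otimes a^o$ extends to $D\{E^o\}\to E\{D^o\}$.

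Condition (G1) is unchanged if either argument of Tor is replaced by a nonzero $D\{Y\}$-vector space, such as $U$.

Assume both conditions, and put $K=D\{D^o\}\supseteq D^e$. By (G2) with $E=D$, a $D$-bimodule is torsion-free as a left $D^e$-module exactly when it is so as a right one. We simply call it *torsion-free*. Lemma 3.2 gives:

> **(T)** If $P$ is a torsion-free bimodule and $Q$ is any bimodule, then $P\otimes_DQ$ and $Q\otimes_DP$ are torsion-free. So is $W\otimes_YN$, for countable $Y$, any right $D\{Y\}$-space $W$ and any left $D\otimes Y$-module $N$.

Call $D$ *good* if it also satisfies:

- **(G3)** $H_2(D,P)=0$ for every torsion-free bimodule $P$.

A subring $A$ of a good ring $D$ is *strong*, written $A\le D$, if $H_1(A,P)\to H_1(D,P)$ is injective for every torsion-free $D$-bimodule $P$. We do not require $A$ to be good. For such $P$, by (1) and (G3), this injectivity is equivalent to each of
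$$P\otimes_{A^e}\Omega_A\to P\otimes_{D^e}\Omega_D\text{ is injective},\qquad\mathrm{Tor}_1^{D^e}(P,\Omega_{D/A})=0.\tag{5}$$

Torsion-free modules stay torsion-free on restriction to a subring. This gives the following facts.

- If $A\le B\le D$ with $B,D$ good, then $A\le D$. Always $k\le D$.
- A union of a chain of strong subrings of a good ring is strong.
- A union of a countable chain of good rings under $\le$ is good, and each member is strong in it.

The field $k(t)$ with frame $\mathbb X(t)$ is good. Indeed, each $k(t)\otimes Y$ is an Ore domain, so its division ring of fractions is flat and unique. This gives (G1) and (G2). Condition (G3) holds because $\Omega_{k(t)}$ is free on $dt$.

**Lemma 4.1.** *If $D$ is good and $P,Q$ are torsion-free bimodules, then $\mathrm{Tor}_1^{D^e}(P,Q)=0$.*

*Proof.* By (3), (T) and (G3), $\mathrm{Tor}_2^{D^e}$ vanishes whenever one argument is torsion-free. Embed $P$ in a right $K$-space $P'$ and $Q$ in a left $K$-space $Q'$. Then
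$$\mathrm{Tor}_1(P,Q)\subseteq\mathrm{Tor}_1(P',Q)\subseteq\mathrm{Tor}_1(P',Q'),$$
and the last group is zero by (G1). ∎

**Proposition 4.2 (amalgamation).** *Let $D_1,D_2$ be good, and let $A$ be strong in both, with the same induced frame. Then $D_1\circ_AD_2$ has a frame extending the given frames which makes it good, with $D_1$ and $D_2$ strong.*

*Proof.* Let $U_1,U_2,U_A$ be the frames. Put
$$U=U_1\circ_{U_A}U_2,\qquad D=\langle D_1,D_2\rangle\subseteq U,\qquad S=D_1*_AD_2.$$
Then $U$ is a frame on $D$. Let $P$ be an $S$-bimodule that is torsion-free over $D_1$ and over $D_2$. Mayer–Vietoris, (G3) and the strongness of $A$ give
$$H_2(S,P)=0,\qquad H_1(D_i,P)\to H_1(S,P)\text{ is injective}.\tag{6}$$

*Step 1.* Let $N$ be a left $S\otimes\mathbb X$-module. By (T), we may apply (6) to $U\otimes_YN$ for each countable $Y\subseteq\mathbb X$. By (2) and a colimit,
$$\mathrm{Tor}_2^{S\otimes\mathbb X}(U,N)=0.$$

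*Step 2.* We have $H_1(D_i,U\otimes_{\mathbb X}U)=0$ by (G1) and a colimit. The map $U\otimes_{U_A}U\to\bigoplus_iU\otimes_{U_i}U$ is injective by Lemma 2.1. So Mayer–Vietoris gives
$$\mathrm{Tor}_1^{S\otimes\mathbb X}(U,U)=0.$$

*Step 3.* For countable $Y$, Lemma 3.1 makes $\mathbb X\otimes_YD\{Y\}$ an $S\otimes\mathbb X$-submodule of $U$. Steps 1 and 2 and flat base change give
$$\mathrm{Tor}_1^{S\otimes Y}(U,D\{Y\})=\mathrm{Tor}_1^{S\otimes\mathbb X}(U,\mathbb X\otimes_YD\{Y\})=0.$$
Thus $H_1(S,U\otimes_YU)=0$. By Lemma 3.3, $D_1$ and $D_2$ are free over $A$. In particular $D=D_1\circ_AD_2$, and (G1) for $D$ follows from (C2).

*Step 4.* Let $E$ satisfy (G1), and put $F=E\{D^o\}$. By (2) and (C2),
$$0=\mathrm{Tor}_1^{E\otimes D^o}(F,F)=H_1(D^o,F\otimes_EF)=H_1(S^o,F\otimes_EF).$$
Mayer–Vietoris and Lemma 2.1 give $F=E\{D_1^o\}\circ_{E\{A^o\}}E\{D_2^o\}$. By Step 3, $D\{E^o\}=D_1\{E^o\}\circ_{A\{E^o\}}D_2\{E^o\}$. So the anti-isomorphisms in (G2) for $D_1$ and $D_2$ combine to give (G2) for $D$.

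Finally, (6) and (C2) give (G3) and $D_i\le D$. ∎

## 5. The differential pregeometry

In this section $D$ is good and $K=D\{D^o\}$. The universal derivation gives a map $d$ from $D$ to the left $K$-space $V=K\otimes_{D^e}\Omega_D$. Define
$$\mathrm{cl}(X)=\{x\in D: dx\in\mathrm{span}_K(dX)\}.$$
This is a pregeometry. Closed sets are kernels of derivations, so they are subrings. If $A\le D$ is good, then by (5) the pregeometry of $A$ is the restriction of that of $D$.

As usual, $B$ is *independent from $C$ over $L$* if every finite subset of $B$ has the same dimension over $L\cup C$ as over $L$.

**Lemma 5.1.** *If $C\subseteq D$ is closed, then $\Omega_{D/C}$ is torsion-free. Consequently $C\le D$.*

*Proof.* Let $T$ be the kernel of $\Omega_{D/C}\to K\otimes_{D^e}\Omega_{D/C}=V/\mathrm{span}(dC)$. Every bimodule map from $\Omega_{D/C}$ to a torsion-free bimodule kills $T$.

Put $W=(D\otimes_CD)/T$, and let $e$ be the class of $1\otimes1$. Multiplication induces $\varepsilon:W\to D$, with torsion-free kernel $Q=\Omega_{D/C}/T$. Since $C$ is closed,
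$$ae=ea\iff a\in C.\tag{7}$$

The kernel $Q_2$ of $\varepsilon\otimes\varepsilon:W\otimes_DW\to D$ fits in an exact sequence
$$0\to Q\otimes_DW\to Q_2\to Q\to0.$$
Both ends are torsion-free, by (T). The sequence stays exact on tensoring with $K$, by Lemma 4.1. Hence $Q_2$ is torsion-free.

The bimodule map $D\otimes_CD\to W\otimes_DW$ given by $a\otimes b\mapsto ae\otimes eb$ sends $\Omega_{D/C}$ into $Q_2$. It therefore kills $T$, and induces $\Delta:W\to W\otimes_DW$.

Fix a left $C$-basis of $D$. The elements $1\otimes b$, for $b$ in this basis, form a left $D$-basis of $D\otimes_CD$. If $T\ne0$, their images satisfy a shortest relation
$$eb_0=\sum_{i=1}^na_ieb_i,$$
where $eb_1,\dots,eb_n$ are left independent. Applying $\Delta$ gives $e\otimes eb_0=\sum a_ie\otimes eb_i$. Substituting the relation instead gives $e\otimes eb_0=\sum ea_i\otimes eb_i$. Hence $a_ie=ea_i$, so $a_i\in C$ by (7). Applying $\varepsilon$ gives $b_0=\sum a_ib_i$, a contradiction.

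Thus $T=0$. Lemma 4.1 and (5) give $C\le D$. ∎

**Lemma 5.2.** *Let $L\subseteq B,C$ be subrings of $D$, with $C\le D$. Suppose that*
$$P\otimes_{B^e}\Omega_{B/L}\to P\otimes_{D^e}\Omega_{D/C}\tag{8}$$
*is injective for every torsion-free $P$. Then $B$ and $C$ are free over $L$, and $\langle B,C\rangle\le D$.*

*Proof.* For $S=B*_LC$ there is an exact sequence
$$P\otimes_{C^e}\Omega_C\to P\otimes_{S^e}\Omega_S\to P\otimes_{B^e}\Omega_{B/L}\to0.$$
By the injectivity of (8), an element of the kernel of $P\otimes_{S^e}\Omega_S\to P\otimes_{D^e}\Omega_D$ comes from the first term. It is zero because $C\le D$. Hence $H_1(S,P)\to H_1(D,P)$ is injective for torsion-free $P$.

By (T) we may take $P=U\otimes_YU$. Then (G1) and Lemma 3.3 give freeness. Now (C2) gives $H_1(\langle B,C\rangle,P)=H_1(S,P)$ for all $P$, so $\langle B,C\rangle\le D$. ∎

**Lemma 5.3.** *If $A\le D$ and $x\notin\mathrm{cl}(A)$, then $x$ is transcendental over $k$, the rings $k(x)$ and $A$ are free over $k$, and $\langle A,x\rangle\le D$. In particular, the framed isomorphism type of $(\langle A,x\rangle,x)$ over $A$ does not depend on $x$.*

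*Proof.* We have $x\notin k$, and $k(x)^e\subseteq K$ is a domain. So $x$ is transcendental. The frame on $k(x)$ is then the Ore quotient of $k(x)\otimes\mathbb X$, and $\Omega_{k(x)}$ is free on $dx$.

There is a left $D^e$-linear map $\Omega_{D/A}\to K$ with $dx\mapsto1$. Take $B=k(x)$, $L=k$ and $C=A$ in (8). Composing with this map gives the canonical map $P\to P\otimes_{D^e}K$, which is injective for torsion-free $P$. Apply Lemma 5.2. ∎

**Lemma 5.4.** *Let $B\le D$, let $C$ be closed, and let $L\subseteq B\cap C$ be a subring. Suppose that $B$ is independent from $C$ over $L$, and that*
$$\mathrm{Tor}_1^{B^e}(Q,\Omega_{B/L})\to\mathrm{Tor}_1^{B^e}(Q,\Omega_{D/C})\tag{9}$$
*is injective for every $B$-bimodule $Q$. Then $B$ and $C$ are free over $L$, and $\langle B,C\rangle\le D$.*

*Proof.* Let $Q$ be a $D$-bimodule. We first show that
$$\mathrm{Tor}_1^{B^e}(Q,\Omega_{D/C})=\mathrm{Tor}_1^{D^e}(D\otimes_BQ\otimes_BD,\Omega_{D/C})\to\mathrm{Tor}_1^{D^e}(Q,\Omega_{D/C})\tag{10}$$
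is injective. Put $Q'=Q\otimes_BD$. The surjections $D\otimes_BQ'\to Q'\to Q$ have kernels $\Omega_{D/B}\otimes_DQ'$ and $Q\otimes_D\Omega_{D/B}$. By (3),
$$\begin{aligned}
\mathrm{Tor}_1^{D^e}(\Omega_{D/B}\otimes_DQ',\Omega_{D/C})&=\mathrm{Tor}_1^{D^e}(Q'\otimes_D\Omega_{D/C},\Omega_{D/B}),\\
\mathrm{Tor}_1^{D^e}(Q\otimes_D\Omega_{D/B},\Omega_{D/C})&=\mathrm{Tor}_1^{D^e}(\Omega_{D/C}\otimes_DQ,\Omega_{D/B}).
\end{aligned}$$
On the right, both first arguments are torsion-free, by Lemma 5.1 and (T). Since $B\le D$, both groups vanish. So (10) is injective.

Now let $P$ be torsion-free. Embed it in a right $K$-space $P'$, and put $Q=P'/P$. Since $B\le D$,
$$K\otimes_{B^e}\Omega_{B/L}=\mathrm{span}(dB)/\mathrm{span}(dL).$$
Independence says that this space embeds in $V/\mathrm{span}(dC)$. So (8) is injective with $P'$ in place of $P$.

An element of the kernel of (8) therefore comes from some $z\in\mathrm{Tor}_1^{B^e}(Q,\Omega_{B/L})$ under the connecting map. The connecting map $\mathrm{Tor}_1^{D^e}(Q,\Omega_{D/C})\to P\otimes_{D^e}\Omega_{D/C}$ is injective, because $C\le D$. So the composite of (9) and (10) kills $z$, and $z=0$. Apply Lemma 5.2. ∎

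## 6. Homogeneity and stationarity

In proving Theorem A we may assume the continuum hypothesis. The theorem asserts the existence of a countable structure whose required properties quantify only over countable sets and maps. The countably closed collapse of $2^{\aleph_0}$ to $\aleph_1$ forces CH and adds no reals. So a witness with universe $\omega$ in the extension is a witness in the ground model.

Build a continuous $\le$-chain $(D_\alpha)_{\alpha<\omega_1}$ of good rings, starting with $k(t)$, by two kinds of step.

- At cofinally many stages, pass to $D_\alpha\circ_kk(t)$. By (C2) there is a derivation into $K$ that vanishes on $D_\alpha$ but not on $t$. Thus $t\notin\mathrm{cl}(D_\alpha)$.
- Let $f$ be a framed isomorphism between strong subrings of $D_\alpha$. Amalgamate two copies of $D_\alpha$ along $f$, using Proposition 4.2. This extends $f$ to an isomorphism between strong subrings whose domain is $D_\alpha$. Repeat with its inverse, so that the range also contains $D_\alpha$.

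By CH only $\aleph_1$ maps $f$ arise. We treat each at cofinally many stages, always continuing from the union of its previous extensions.

Let $\mathbb M=\bigcup D_\alpha$, with the union frame and the union pregeometry cl. Its dimension is $\aleph_1$. Let $\Gamma$ be its group of framed automorphisms, and let $\Gamma_X$ be the pointwise stabilizer of $X$. By construction:

> $(*)$ Every framed isomorphism between strong subrings of some $D_\alpha$ extends to an element of $\Gamma$.

Each $g\in\Gamma$ maps $D_\alpha$ onto itself for a club of $\alpha$. So $\Gamma$ preserves cl, and preserves the property of being strong in some $D_\alpha$.

**Proposition 6.1.** *Let $A\subseteq\mathbb M$ be countable.*

1. *Any two sequences of the same length $\le\omega$, each independent over $A$, are conjugate under $\Gamma_A$.*
2. *For countable $B,C$ there is $g\in\Gamma_A$ with $gB$ independent from $C$ over $A$.*

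*Proof.* For (1), choose $D_\alpha$ containing $A$ and both sequences. The ring $\mathrm{cl}(A)\cap D_\alpha$ is strong by Lemma 5.1. Adjoin the terms of each sequence one at a time, using Lemma 5.3. This gives isomorphic strong subrings, so $(*)$ applies.

For (2), use (1) to move a basis of $B$ over $A$ to a sequence independent over $A\cup C$. ∎

**Proposition 6.2 (stationarity).** *Let $A,Z_0\subseteq\mathbb M$ be countable, with $Z=\mathrm{cl}(Z_0)$ of infinite dimension. There is a countable set $L$, with $Z_0\subseteq L\subseteq Z$, having the following property.*

*If $g\in\Gamma_L$, $C$ is countable, and both $A$ and $gA$ are independent from $C$ over $Z$, then some $h\in\Gamma_{L\cup C}$ agrees with $g$ on $A$.*

We call such an $L$ a *base* for $A$ over $Z$.

*Proof. Step 1: choice of $L$.* A *test* over a countable subring $B$ is a functor
$$\mathcal T=\mathrm{Tor}_1^{B_0^e}(Q,-),$$
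where $B_0\subseteq B$ is finitely generated and $Q$ is a finitely presented $B_0$-bimodule. There are countably many tests over $B$, up to isomorphism.

For a fixed test and large $\alpha$, the countable groups $\mathcal T(\Omega_{D_\alpha/(Z\cap D_\alpha)})$ form a continuous direct system with colimit $\mathcal T(\Omega_{\mathbb M/Z})$. An element that dies in the colimit dies at a countable stage. So the map to the colimit is injective for a club of $\alpha$.

By diagonal intersection there is a limit ordinal $\alpha$ such that, with $B=D_\alpha\supseteq A\cup Z_0$ and $L=B\cap Z$,
$$\mathcal T(\Omega_{B/L})\to\mathcal T(\Omega_{\mathbb M/Z})\quad\text{is injective for every test over }B.\tag{11}$$

*Step 2: if $F\supseteq Z$ is closed and independent from $B$ over $L$, then (11) holds with $F$ in place of $Z$.*

Suppose $z\in\mathcal T(\Omega_{B/L})$ dies in $\mathcal T(\Omega_{\mathbb M/F})$. Then $z$ comes from some $z_1\in\mathcal T(\Omega_{B_1/L_1})$ that dies in $\mathcal T(\Omega_{\mathbb M/F_1})$. Here $B_1\subseteq B$, $L_1\subseteq L$ and $F_1\subseteq F$ are finitely generated, with $B_0\subseteq B_1$ and $L_1\subseteq B_1\cap F_1$.

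Let $\bar c$ be a basis of $F_1$ over $L$. It is independent over $B$. Choose a finite tuple $\bar\ell$ in $L$ with $F_1\subseteq\mathrm{cl}(\bar\ell\bar c)$. Since $L$ has infinite dimension, it contains a tuple $\bar c'$ of the same length that is independent over $B_1\bar\ell$. By Proposition 6.1, some $\sigma\in\Gamma_{B_1\bar\ell}$ sends $\bar c$ to $\bar c'$. Then $\sigma F_1\subseteq Z$.

Thus $\sigma$ induces a $B_1$-bimodule map $\Omega_{\mathbb M/F_1}\to\Omega_{\mathbb M/Z}$, compatible with the maps from $\Omega_{B_1/L_1}$. So $z_1$ dies in $\mathcal T(\Omega_{\mathbb M/Z})$, and $z=0$ by (11).

*Step 3: freeness.* Let $F$ be as in Step 2, let $\beta$ be large, and put $F_\beta=F\cap D_\beta$. The map $\Omega_{B/L}\to\Omega_{\mathbb M/F}$ factors through $\Omega_{D_\beta/F_\beta}$. Every $B$-bimodule is a directed colimit of finitely presented ones, and each of those is induced from a finitely generated subring. So Step 2 gives the injectivity of (9) for $B,L,F_\beta$ inside $D_\beta$.

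By Lemma 5.4, $B$ and $F_\beta$ are free over $L$ and generate a strong subring of $D_\beta$. The group $\Gamma_L$ preserves $Z=\mathrm{cl}(L)$. So the same conclusion holds for every $\Gamma_L$-conjugate of $B$ that is independent from $F$ over $L$.

*Step 4.* Given $g$ and $C$, put $F=\mathrm{cl}(L\cup C)$. By Proposition 6.1(2) and transitivity of independence, there are $g_1\in\Gamma_{A\cup L}$ and $g_2\in\Gamma_{gA\cup L}$ such that $g_1B$ and $g_2gB$ are both independent from $F$ over $L$.

Take $\beta$ large, with $C\subseteq D_\beta$. By Step 3, the map $g_2gg_1^{-1}$ on $g_1B$ and the identity on $F_\beta$ combine to a framed isomorphism of strong subrings
$$\langle g_1B,F_\beta\rangle\to\langle g_2gB,F_\beta\rangle.$$
Extend it by $(*)$ to obtain $h$. ∎

## 7. Coding the bases: proof of Theorem A

The bases above are countable, whereas QM5 requires finite information. We therefore name bases by finite sets.

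Fix a countably infinite independent set $I\subseteq\mathbb M$. Put $G=\Gamma_I$ and $[X]=\mathrm{cl}(X\cup I)$. Let $r$ be the dimension function of the pregeometry $[\,\cdot\,]$. All bases below are chosen to contain $I$.

### Configurations

A *code* is a pair $(c,\lambda)$, where $c\subseteq\mathbb M$ is a finite set, called its *support*, and $\lambda$ is an $\omega$-sequence in $[c]$. A *configuration* is a finite set $A\subseteq\mathbb M$, together with a set of codes having distinct supports contained in $A$, such that
$$\delta(X):=r(X)-\#\{\text{codes with support contained in }X\}\ \ge\ 0\qquad(X\subseteq A).$$
Subsets carry the induced configuration. The function $\delta$ is submodular. For a subconfiguration $A$ of $B$, write $A\lhd B$ if $\delta(X)\ge\delta(A)$ whenever $A\subseteq X\subseteq B$.

Let $A^*$ consist of $A$ and all terms of the sequences in its codes. It is countable, and $[A^*]=[A]$. An *isomorphism* $A\to A'$ is a bijection induced by some $g\in G$ that carries the codes of $A$ onto those of $A'$. Since supports are distinct, $g|_A$ determines $g|_{A^*}$.

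We use three kinds of $\lhd$-extension.

**(E1)** Add a point and no code.

**(E2)** Given $E\subseteq B$, choose a base $L$ for $B^*$ over $[E]$, an enumeration $\lambda$ of $L$, and a point $t\notin[B]$. Add $t$ and the code $(E\cup\{t\},\lambda)$. Then $\delta(B\cup\{t\})=\delta(B)$.

**(E3)** Given $A\lhd B$ and $A\lhd C$, use Proposition 6.1 to move $B$, fixing $A^*\cup I$, so that it is $r$-independent from $C$ over $A$. The set $A'=B\cap C$ lies in $[A]$. So in both $B$ and $C$ it carries only the codes of $A$, and $\delta(A')=\delta(A)$. Give $B\cup C$ the codes of $B$ and $C$. For $B\subseteq X\subseteq B\cup C$,
$$\delta(X)-\delta(B)=\delta(X\cap C)-\delta(A')\ge0.$$
So $B\lhd B\cup C$, and likewise $C\lhd B\cup C$.

In each case $\delta$ stays nonnegative, because for an extension of $B$ submodularity gives $\delta(X)\ge\delta(X\cap B)+\delta(X\cup B)-\delta(B)$.

There are only countably many amalgamation problems among countably many isomorphism types. Closing off in $\omega$ steps, we therefore obtain a $G$-invariant class $\mathcal C$ of configurations with these properties:

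- It contains $\emptyset$, has countably many isomorphism types, and is closed under subconfigurations.
- It has the amalgamation property for $\lhd$.
- For $B\in\mathcal C$, it contains the (E1)-extension by each element of $\langle B\rangle$, an (E1)-extension by a point outside $[B]$, and an (E2)-extension for each $E\subseteq B$.

### The limit

The usual Fraïssé construction gives a $\lhd$-chain of length $\omega$ in $\mathcal C$ whose union $M\subseteq\mathbb M$ satisfies:

> **(R)** If $A\lhd M$ is finite and $A\lhd B\in\mathcal C$, then $gB\lhd M$ for some $g\in G$ fixing $A^*$ pointwise.

Let $\Lambda$ be the group of permutations of $M$ whose finite restrictions are isomorphisms of configurations. They are restrictions of $k$-algebra automorphisms on each finite set. By (R) and back-and-forth, every isomorphism between finite $\lhd$-subsets of $M$ extends to an element of $\Lambda$.

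By (R), $M$ is a countable subring of $\mathbb M$ of infinite $r$-dimension. Its centre is $k$. Indeed, given $z\in M\setminus k$, choose $x\in M\setminus[z]$. By Lemmas 5.1 and 5.3, $k(x)$ is free over $k$ from a subring containing $z$. Thus $xz\ne zx$.

For finite $X\subseteq M$ put
$$\partial(X)=\min\{\delta(X'):X\subseteq X'\subseteq M,\ X'\text{ finite}\}.$$
The function $\delta$ is nonnegative, integer-valued and submodular, with $\delta(\emptyset)=0$ and $\delta(X\cup\{x\})\le\delta(X)+1$. As in [Hr], it follows that $\partial$ is the dimension function of a pregeometry $\mathrm{Cl}$ on $M$. Moreover, $A\lhd M$ exactly when $\delta(A)=\partial(A)$, and such sets are closed under intersection. Also $[X]\cap M\subseteq\mathrm{Cl}(X)$. We record two consequences.

**(F1)** *If $H$ is Cl-closed and $B\lhd M$ is finite, then $B\cap H\lhd M$. Hence $H$ is a directed union of finite $\lhd$-subsets of $M$.*

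Choose $E\supseteq B\cap H$ with $\delta(E)=\partial(B\cap H)$. Then $E\lhd M$ and $E\subseteq H$, so $B\cap H=B\cap E\lhd M$.

**(F2)** *Suppose finite sets $B,C\lhd M$ are Cl-independent over $E=B\cap C$. Then $B\cup C\lhd M$, the sets $B,C$ are $r$-independent over $E$, and every code of $B\cup C$ belongs to $B$ or to $C$.*

All three statements follow from equality in
$$\partial(B\cup C)\le\delta(B\cup C)\le\delta(B)+\delta(C)-\delta(E)=\partial(B\cup C).$$

### Verification of the axioms

Expand the division ring $M$ by constants for $k$ and a predicate for each $\Lambda$-orbit of finite tuples. The language is countable, and quantifier-free types of finite tuples correspond to $\Lambda$-orbits. So QM1, QM3 and the case $H=\emptyset$ of QM5 hold. Adding a point outside $[B]$ by (E1) raises $\delta$ by one, so (R) gives QM2.

**QM4.** Let $f:H\to H'$ preserve types, with $a\notin H$ and $a'\notin H'$. Take a finite $C\lhd M$ inside $H$, and $\nu\in\Lambda$ agreeing with $f$ on $C$. Both $a$ and $\nu^{-1}a'$ lie outside $\mathrm{Cl}(C)$.

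For any $x\notin\mathrm{Cl}(C)$ we have $\partial(C\cup\{x\})=\delta(C)+1$. So $x\notin[C]$, the set $C\cup\{x\}$ carries no new code, and $C\cup\{x\}\lhd M$. By Proposition 6.1, the configurations $C\cup\{a\}$ and $C\cup\{\nu^{-1}a'\}$ are isomorphic over $C$. Hence $\mathrm{tp}(C,a)=\mathrm{tp}(fC,a')$. By (F1), this proves QM4.

**QM5.** Let $f:H\bar b\to H'\bar b'$ preserve types, with $H$ closed, and let $a\in\mathrm{Cl}(H\bar b)$. Choose a finite $E_0\subseteq H$ such that $a\in\mathrm{Cl}(E_0\bar b)$ and $\bar b$ is Cl-independent from $H$ over $E_0$. Choose a finite $B\lhd M$ with
$$E_0\bar ba\subseteq B\subseteq\mathrm{Cl}(E_0\bar b),$$
and put $E=B\cap H$. Then $E\lhd M$ by (F1), and $\mathrm{Cl}(E\bar b)\cap H=\mathrm{Cl}(E)$.

By (R), there is an (E2)-extension $B_1=B\cup\{t\}\lhd M$. Its new code has support $E_1=E\cup\{t\}$ and enumerates a base $L$ for $B^*$ over $[E]$. Since $\delta(E_1)=\delta(E)$, we have $t\in\mathrm{Cl}(E)\subseteq H$.

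Choose $\mu\in\Lambda$ agreeing with $f$ on $E_1\bar b$. We claim that $a'=\mu a$ works.

Let $C\lhd M$ be finite, with $E_1\subseteq C\subseteq H$. Choose $\nu\in\Lambda$ agreeing with $f$ on $C\bar b$, and put $\rho=\nu^{-1}\mu$. Then $\rho$ fixes $E_1\bar b$ pointwise. Both $B_1$ and $\rho B_1$ lie in $\mathrm{Cl}(E\bar b)$ and meet $\mathrm{Cl}(E)$ in $E_1$. So each meets $C$ in $E_1$ and is Cl-independent from $C$ over $E_1$. Thus (F2) applies to the pairs $B_1,C$ and $\rho B_1,C$. Since $t\notin[B]$ and $t\notin[\rho B]$, transitivity shows that $B$ and $\rho B$ are each $r$-independent from $C$ over $E$.

Let $g\in G$ induce $\rho$ on the configuration $B_1$. It fixes the support $E_1$, hence the code on it, and so fixes $L$ pointwise. Both $B^*$ and $gB^*=(\rho B)^*$ are independent from $C^*$ over $[E]$. Since $L$ is a base, some $h\in G$ fixes $C^*$ pointwise and agrees with $g$ on $B^*$.

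The code on $E_1$ belongs to $C$. So by (F2), $h$ induces an isomorphism $B\cup C\to\rho B\cup C$ between $\lhd$-subsets of $M$. Extend it to $\tau\in\Lambda$. Then $\tau$ fixes $C\bar b$ and sends $a$ to $\rho a$. Hence $\nu\tau$ agrees with $f$ on $C\bar b$ and sends $a$ to $a'$. As $C$ was arbitrary, QM5 holds.

This proves Theorem A. ∎

## 8. Proof of Corollary B

Let $\mathcal K(M)$ be the smallest class containing $M$ and its closed substructures, and closed under isomorphisms and unions of chains of closed embeddings. By [BHHKK, §2 and Proposition 6.2], it is a quasiminimal excellent class with exactly one member of each dimension, up to isomorphism. By [Ki, Lemma 5.1], for each member $N$ and each $X\subseteq N$, the group $\mathrm{Aut}(N/X)$ is transitive on $N\setminus\mathrm{Cl}(X)$.

Let $N$ have dimension $\kappa$. Closed subsets of $M$ are subrings, so $N$ is a division ring. It has cardinality $\kappa$, because finite sets have countable closure. Each finite subset of $N$ lies in a closed copy of $M$, so the centre of $N$ is $k$.

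(1) Give $N$ the pure ring structure, or $N^\times$ the pure group structure. Over each finite set $A$, the automorphism group has a cocountable orbit. So the structure is quasiminimal.

Let $\mathrm{bcl}(A)$ be the union of the countable orbits over $A$, and extend bcl to all sets by finite character. This is an invariant closure operator. For finite $A$, the set $\mathrm{bcl}(A)$ is countable and its complement is one orbit.

If $a\notin\mathrm{bcl}(A)$ and $b\notin\mathrm{bcl}(Aa)$, then $(a,b)$ is conjugate over $A$ to a pair that is Cl-independent over $A$. Hence $a\notin\mathrm{bcl}(Ab)$, which is the exchange property. So bcl is an $\omega$-homogeneous pregeometry of dimension $\kappa$.

(2) The monster model of a quasiminimal group is regular, and its generic type is generically stable if the group has size greater than $\aleph_1$. See [PT], or [GK, §§1–2].

(3) If $k=\mathbb F_2$, then $N^\times$ has trivial centre. The centralizer of a nontrivial element is a proper definable subgroup, so it is countable. Each nontrivial conjugacy class is therefore uncountable, hence cocountable. Any two such classes meet, so they coincide. ∎
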